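\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\1}{\mathbf 1}
\newcommand{\les}{\lesssim}
\newcommand{\lea}{\lessapprox}
\newcommand{\tO}{\widetilde O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\cV}{\mathcal V}
\newcommand{\np}{\nabla^\perp}
\begin{document}

\begin{center}
{\Large\sc Smooth Vortex Tubes that Collapse\\[2pt] at Childress's Rate}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\setcounter{section}{-1}
\section{\sc Introduction}

A perfect fluid filling space obeys the Euler equations
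\begin{equation}\label{euler}
\partial_tu+u\cdot\nabla u=-\nabla P,\qquad \nabla\cdot u=0,\qquad u(\cdot,0)=u^0 .
\end{equation}
The vorticity $\omega=\nabla\times u$ is frozen into the fluid, so a vortex tube becomes more intense as it becomes thinner. A smooth solution continues as long as $\int\sup|\omega|\,dt$ is finite \cite{BKM}. The geometric criteria of Constantin--Fefferman--Majda \cite{CFM} and C\'ordoba--Fefferman \cite{CF} limit what a tame tube can do, under an assumption on the velocity. By \cite{CF}, a regular tube keeps a positive volume as long as $\int\sup|u|\,dt$ is finite. Two questions lie behind these results. How fast can a smooth flow of finite energy squeeze a tame tube? Can the tube generate unbounded velocity?

Finite-time blowup from smooth data has recently been announced \cite{OAI,ABC}. We consider the tamest tubes of all, those whose vortex lines are coaxial circles. Such flows, called axisymmetric without swirl, stay smooth for all time \cite{UY}, so the questions concern $t\to\infty$. Childress \cite{Ch} conjectured that the largest possible growth of $\sup|\omega|$ is $t^{4/3}$. With Gilbert and Valiant \cite{CGV} he gave a formal and numerical description of the extremal flow. Two opposite rings collide head on and expand. They keep their energy while shedding their volume into a thin tail, and their cross section approaches the Sadovskii dipole.

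The upper bound $t^{4/3}$ is due to Lim--Jeong \cite{LJ}; see also \cite{SWZ,EY}. Lower bounds were obtained in \cite{CJ,GMT,EY,CFQ}. They reach linear growth at most times when $\omega/r$ is a patch \cite{CFQ}, and \cite{EY} gives $t^{1/4}$ along a sequence of times for smooth data. The closest work is the very recent preprint \cite{Coll}. Its Theorem~1.1 realizes Childress's scenario for a patch, that is, for discontinuous vorticity, with the help of a computer-assisted nondegeneracy theorem (see \cite{dPMW}). We know that preprint only through its main statement, and we use nothing from it.

Here we prove Childress's conjecture for \emph{smooth, compactly supported} vorticity. The velocity grows like $t^{1/3}$, and nearly all the kinetic energy concentrates in a tube whose volume tends to zero. We then show that these exponents are \emph{generic}: the typical smooth flow without swirl attains them along a sequence of times. The proof uses no computer assistance.

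The main difficulty is that the dipole shrinks. Any irrotational fluid trapped in its core, however little, would eventually fill it. Orbital stability is therefore not enough, and we must show that no such fluid ever enters. We construct a dipole that leaks through its rear corner. A weighted energy then shows that the true flow stays so close to it that the leak is never reversed. The boundary of the dipole might carry finitely many undamped oscillations. We show that, if so, erosion amplifies them, and so they can be suppressed by the choice of initial data. We do not prove that they are absent, and we do not claim that the scenario is stable.

Several tools are borrowed. The relative energies are of Arnold's type, and the symmetrization of the nonlinear term goes back to Delort \cite{De}. Moving cutoffs and the reduction to a linear Liouville theorem follow Martel--Merle \cite{MM}. The final selection is Wa\.zewski's principle, used as in \cite{CMM}.

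\section{\sc Rings and the Sadovskii Dipole}

In cylindrical coordinates $(r,\theta,x_3)$, an axisymmetric flow without swirl has $\omega=-r\,\xi(r,x_3,t)\,e_\theta$, and the scalar $\xi$ is carried by the fluid. If $\xi$ is odd in $x_3$ at time zero, it remains odd.

Let $H=\{z=(x,y):y>0\}$; we call $\partial H$ the \emph{wall}. Put $\bar z=(x,-y)$, $\np=(\partial_y,-\partial_x)$, and
\[
G(z,z')=\frac1{4\pi}\log\Big(1+\frac{4yy'}{|z-z'|^2}\Big),\qquad
E(D)=\frac12\iint_{D\times D}G,\qquad Z(D)=\int_Dy .
\]
We use the following theorem of Choi--Jeong--Sim \cite[\S1.2]{CJS}, rescaled to unit speed. (Huang--Tong \cite{HT} give another construction.)

\emph{There is a bounded open set $D=\{|x|<l(y)\}\subset H$ that maximizes $E$ among bounded open sets with the same $Z$. With $\psi_*=G\1_D$ and $\Psi=\psi_*-y$, one has $D=\{\Psi>0\}$ and $\Psi_y(0,0)>0$.}

We fix such a $D$ and put $\Gamma=\partial D\cap H$.

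\section{\sc Statement of the Main Results}

\begin{thm}
Given $\delta_0>0$, there is a global smooth solution of \eqref{euler}, axisymmetric without swirl, with $\omega(\cdot,0)\in C_c^\infty(\R^3)$, with $\xi$ odd in $x_3$ and $0\le\xi\le1$ for $x_3>0$, which has the following properties. There are $\kappa>0$ and functions
\[
R(t)=(1+o(1))\,\kappa\,t^{4/3},\qquad a(t)=(1+o(1))\,\frac4{3t}\qquad(t\to\infty)
\]
such that, for large $t$:
\begin{enumerate}
\item[\rm(a)] $\|\omega(t)\|_\infty=(1+o(1))\,\kappa\,t^{4/3}$ and $ct^{1/3}\le\|u(t)\|_\infty\le Ct^{1/3}$.
\item[\rm(b)] $\xi(R+ax,ay,t)-\1_D(x,y)$ is $O(t^{-2})$ in $L^1$ of each bounded subset of $H$.
\item[\rm(c)] A fraction at least $1-\delta_0$ of the kinetic energy lies within distance $Ca(t)$ of the circle $\{r=R(t),\,x_3=0\}$, hence in a tube of volume $O(t^{-2/3})$.
\end{enumerate}
\end{thm}

Let $\mathcal F$ be the Fr\'echet space of divergence-free fields in $\bigcap_sH^s(\R^3)$. Let $\mathcal F_0$ be the closed subspace of axisymmetric fields without swirl.

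\begin{thm}
Let $\Lambda(t)\to\infty$, however slowly. Every $u^0\in\mathcal F_0$ gives $\|\omega(t)\|_\infty\le C(1+t)^{4/3}$. For all $u^0$ outside a meager subset of $\mathcal F_0$,
\begin{equation}\label{gen}
\limsup_{t\to\infty}\Lambda(t)\frac{\|\omega(t)\|_\infty}{t^{4/3}}
=\limsup_{t\to\infty}\Lambda(t)\frac{\|u(t)\|_\infty}{t^{1/3}}=\infty .
\end{equation}
For all $u^0$ outside a meager subset of $\mathcal F$, either the solution blows up in finite time or \eqref{gen} holds.
\end{thm}

\section{\sc Calculus Formulas in a Moving Frame}

Given positive functions $R(t)$ and $a(t)$, put
\[
x=\frac{r^2-R^2}{2Ra},\quad y=\frac{x_3}a,\quad d\tau=R\,dt,\quad
\e=\frac aR,\quad V=\frac{R_\tau}a,\quad\beta=-\frac{a_\tau}a .
\]
Write the Stokes stream function as $R^2a^2\psi$. In $y>0$ the Euler equations become
\begin{equation}\label{frame}
D_\tau\xi:=(\partial_\tau+v\cdot\nabla)\xi=0,\qquad
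v=\np\psi-V(1+\e x,0)+\beta z,\qquad \e_\tau=-(\beta+\e V)\e,
\end{equation}
where $-\psi_{xx}-(1+2\e x)^{-1}\psi_{yy}=\xi$ and $\psi=0$ on the wall. The conserved energy is a fixed multiple of $R^3a^4\int\psi\xi$.

We have $\psi=G_\e\xi$ with the classical kernel
\[
G_\e(z,z')=\frac{\sqrt{ww'}}{2\pi}\,[F(\varrho_-)-F(\varrho_+)],\qquad
\varrho_\pm=\frac{(w-w')^2+\e^2(y\pm y')^2}{ww'},\qquad w=\sqrt{1+2\e x}.
\]
Here $F(\varrho)=\int_0^\pi(2-2\cos\theta+\varrho)^{-1/2}\cos\theta\,d\theta$ is decreasing and convex. It has the form $F_1\log\varrho+F_2$, with $F_1,F_2$ smooth on $[0,\infty)$ and $F_1(0)=-\frac12$. So $G_\e$ is symmetric and positive, and $G_0=G$. Writing the bracket as an integral of $-F'$ and differentiating, we find for $|\e z|,|\e z'|\le\frac14$ that
\begin{gather}
G_\e\les G,\qquad|\nabla_zG_\e|\les\frac{y'}{|z-z'||z-\bar z'|},\qquad
|\partial_xG_\e|\les\frac{yy'}{|z-z'||z-\bar z'|^2},\label{G1}\\
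|(\partial_x+\partial_{x'})G_\e|\les\e G,\quad
|(\partial_y+\partial_{y'})G_\e|\les\frac{y+y'}{|z-\bar z'|^2},\quad
\partial_xG_\e\ge-C\e G\ \text{ if }x\le x'.\label{G2}
\end{gather}
On bounded sets, $\partial_\e G_\e$ also obeys \eqref{G1} in absolute value, and
\begin{equation}\label{G3}
(\partial_x+\partial_{x'})G_\e=\e\,\big(G-(x-x')\partial_xG\big)+O\big(\e^2(1+G)\big).
\end{equation}
If $|f|\le1$ has bounded support, then $\nabla G_\e f$ is log-Lipschitz and $|\partial_xG_\e f|\les y\log(2+1/y)$. We shall often bound $|\nabla G_\e f(z)|\les\int|f|/|z-z'|$ by three rules:
\begin{equation}\label{rules}
\parbox{0.84\textwidth}{a piece of mass $M$ contributes $O(M^{1/2})$; at distance $d$ from $z$ it contributes $O(M/d)$; a piece within distance $d$ of a Lipschitz graph of length $\rho$ contributes $O(d\log(2+\rho/d))$.}
\end{equation}

Childress's scaling is $V=1$, $\beta=\frac34\e$. In that case
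\[
v=\np(\psi-y)+\e b,\qquad b=(-x/4,\ 3y/4).
\]

\section{\sc The Shape of the Dipole}

\begin{lem}\label{shape}
The function $U=\Psi/y$ is strictly decreasing in $|x|$ on $\overline H$, and $U_y<0$ in $H$. The set $\Gamma$ is an arc, locally $C^{1,\alpha}$ for all $\alpha<1$, on which $\nabla\Psi\ne0$. It joins a front corner $(\ell,0)$ to a rear corner $(-\ell,0)$. Let $\iota=\ell-|x|$, and let $\rho$ be the distance to the nearer corner. Near the corners,
\begin{equation}\label{corner}
\Psi_\iota=\lambda_0(\rho)\,y+O(\rho),\qquad\Psi_y=\lambda_0(\rho)\,\iota+O(\rho),\qquad
\lambda_0(\rho)=\Big(\frac1\pi+o(1)\Big)\log\frac1\rho .
\end{equation}
\end{lem}

\begin{proof}
For $x>0$ we have $-\Psi_x=\int[G(z;l(y'),y')-G(z;-l(y'),y')]\,dy'$, with nonnegative integrand. Hence $U_x\le-cx$ on bounded parts of the quadrant $H_+=\{x,y>0\}$. Since $U(0,0)>0$ and $U\to-1$ at infinity, $U(\cdot,0)$ has exactly one positive zero $\ell$. In $H_+$, $\Gamma$ is a $C^{1,\alpha}$ curve and $\nabla\1_D=\nabla\Psi\,ds$, where $ds$ is the measure $|dz|/|\nabla\Psi|$ on $\Gamma$. The positive function $-\Psi_x$ solves $-\Delta f=f\,ds$ in $H_+$. Therefore
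\begin{equation}\label{AP}
\int|\nabla f|^2\ge\int_\Gamma f^2ds\qquad\text{for }f\in H^1\cap C_c(H_+).
\end{equation}
Let $w=x\Psi_y-y\Psi_x-x\Psi/y=y(xU_y-yU_x)$. A direct calculation gives
\[
(-\Delta+2y^{-2})\,w=w\,ds-(x/y)\1_D .
\]
The function $w$ is continuous, vanishes on $\partial H_+$ and at infinity, and has $\nabla w\in L^2$ by Hardy's inequality. Test with $f=(w-c)_+$, $c>0$, and use \eqref{AP}. This gives $2\int wf\,y^{-2}\le c\int f\,ds$. Now $cf\le w_+^2$, and $\int w_+^2ds<\infty$ by \eqref{AP}. Letting $c\to0$ we get $w\le0$. So $U_y\le(y/x)U_x\le-cy$ on bounded sets, and the claims about $U$ and $\Gamma$ follow.

At the front corner $z_0$, put
\[
\lambda_0(\rho)=\frac2\pi\int_{D\setminus B(z_0,2\rho)}\frac{(\ell-x')\,y'}{|z'-z_0|^4}\,dz' .
\]
This is positive and increases as $\rho\downarrow0$. The part of $D$ inside $B(z_0,2\rho)$ contributes $O(\rho)$ to $\nabla\psi_*$. The potential of the rest is harmonic and odd in $B(z_0,\rho)$, with third derivatives $O(1/\rho)$. Since $\nabla\Psi(z_0)=0$, Taylor's formula gives the first two identities in \eqref{corner}. If $\lambda_0$ were bounded, $D$ would have density zero at $z_0$, and the errors would be $o(\rho)$. Then $\Psi>0$ in the sector $\iota>y$, a contradiction. So $\lambda_0\to\infty$, and $D$ is asymptotically a quadrant at $z_0$. Inserting this in the integral gives the last identity.
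\end{proof}

\noindent{\bf Conventions.} We fix a small $\sigma>0$. The constants in $\les$, $\asymp$ and $O$ may depend on $\sigma$. We write $X\lea Y$, or $X=\tO(Y)$, for $|X|\les\e^{-C\sigma}Y$ with $C$ independent of $\sigma$. We take $\sigma$ so small that all the exponents $C\sigma$ below are less than $10^{-3}$, and then $\e$ small. Put
\[
L=\log\frac1\e,\qquad\rho_1=\e^{0.98},\qquad\rho_2=(\e/L)^{1/2},\qquad\rho_3=\e^\sigma,\qquad\lambda=\log(2+1/\rho).
\]

\noindent{\bf The collar.} The field $\np\Psi$ runs along $\Gamma$ from front to rear, and $s$ is its time parameter. Fix a foliation of a neighborhood of $\overline\Gamma$ by transversal segments, called \emph{leaves}. They are horizontal near the front corner, and they are the level lines of $\gamma=y+\iota$ near the rear corner. Label them by a smooth function $p$ that increases along the flow, converges as $\e\to0$, and satisfies
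\[
p=\log y\ \text{ near the front},\qquad p=-\log\Big(\gamma+\sqrt{\gamma^2+\rho_2^2}\Big)\ \text{ near the rear}.
\]
We use only the leaves from $y=\rho_1$ to $\gamma=-4\rho_3$. They form an interval $I_\e$ of length $O(L)$. The \emph{collar} is the part of these leaves given by $|\iota|\le2y$ near the front, by a thin neighborhood of $\Gamma$ in the middle, and by
\[
\iota\le y/2,\qquad C_0^{-1}e^{-p}\le y\le C_0e^{-p}
\]
near the rear, with $C_0$ large. Its part in $\gamma\le\rho_2$, which bends to the left along the wall, is the \emph{neck}. We allow $\e=0$, in which case $I_0=\R$ and there is no neck.

By \eqref{corner}, on the collar
\begin{equation}\label{collar}
y\asymp e^{-|p|},\qquad\lambda\asymp1+|p|,\qquad|\nabla p|\asymp1/\rho,\qquad
|\nabla\Psi|\les\lambda\rho,\qquad\np\Psi\cdot\nabla p\asymp\lambda .
\end{equation}
In estimates, $ds$ stands for any measure comparable to $dp/\lambda$. The oscillation of $\Psi$ across a leaf is comparable to $S=\lambda\rho y$. We have $S\asymp\e$ in the neck and $S\asymp\lambda y^2$ elsewhere.

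For $z,z'$ in the collar, $|z-z'|\gtrsim\rho\min(1,|p-p'|)$. Hence
\begin{equation}\label{maj}
G_\e(z,z')\les\cG(p-p'),\qquad\cG(p)=e^{-|p|}(1+|p|^{-\sigma}).
\end{equation}
This also holds if $z'$ lies on a leaf of the neck, between the collar and the wall. If $z,z'$ are moved along their leaves by at most $\delta y$ and $\delta'y'$, then by \eqref{G1}, \eqref{maj} and interpolation, $G_\e$ changes by
\begin{equation}\label{move}
O\Big((\delta+\delta')^{1-\sigma}e^{-|p-p'|}\big(1+|p-p'|^{\sigma/2-1}\big)\Big).
\end{equation}
By Schur's test, the kernel $\cG(p-p')\,ds'$ is bounded on all the Lebesgue spaces with a weight whose logarithm is $(1-\sigma)$-Lipschitz in $p$. Since $ds'\asymp dp'/\lambda'$, its part in $|p|+|p'|\ge P$ has norm $O(1/P)$. The same is true of
\[
\cI h=\int_{p'<p}h\,ds'
\]
on spaces of functions of size $e^{cp}$, $c>0$. We refer to this as \emph{smallness at the ends}. It makes these operators compact, and it turns local convergence of their kernels into convergence in norm.

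\noindent{\bf The drift.} We need a stream function for $b$ along $\Gamma$. Write $\Gamma$ as $x=\pm l(y)$ away from its top, and as $y=Y(x)$ near the top. Let $B+\frac34xy$ equal $\frac12\int_0^yl$ on the front part, $\frac12|D|-\frac12\int_0^yl$ on the rear part, and $\frac12xy+\frac12\int_x^\ell Y$ near the top. These agree to first order on $\Gamma$, and we join them by a partition of unity. Then $B\in C^{1,1}(\overline H)\cap C^2(H)$ near $\overline D$, and
\begin{equation}\label{bprime}
b^\circ:=b-\np B\quad\text{vanishes on }\Gamma,\qquad\nabla\cdot b^\circ=\tfrac12 .
\end{equation}
Near the corners $b^\circ$ is horizontal. On the wall, $B=0$ near the front corner and $B=|D|/2$ near the rear corner. This difference is the leak.

\noindent{\bf Symmetrization.} Let $\Theta=G_\e f-y+\e B$, where $|f|\le1$ has bounded support, and suppose $|\nabla\Theta|\les\lambda\rho$ on the collar. Then also $|\Theta_x|\les\lambda y$. Let $m=e^{-2\sigma p}$ and $\cV=m\np\Theta$, with primes denoting values at $z'$. We claim that
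\begin{equation}\label{sym}
|\cV\cdot\nabla_zG_\e+\cV'\cdot\nabla_{z'}G_\e|\les(m\lambda+m'\lambda')\,\cG(p-p').
\end{equation}
For $|p-p'|\ge1$, bound each term by \eqref{G1}. Otherwise write the sum as $(\cV-\cV')\cdot\nabla_zG_\e+\cV'\cdot(\nabla_z+\nabla_{z'})G_\e$, and use \eqref{G1}, \eqref{G2} and $|\cV-\cV'|\les m\lambda\rho\,(|z-z'|/\rho)^{1-\sigma}$.

If $\gamma(z')\le-\rho_3$, then $y'\lea\e$. Keeping the factors $y'$ in \eqref{G1} and \eqref{G2}, the same computation gives:
\begin{equation}\label{symend}
\parbox{0.84\textwidth}{for such $z'$, the left side of \eqref{sym} and $|z-z'|\,|\cV\cdot\nabla_zG_\e|$ are bounded by a function of $(p,p')$ whose integrals in $p$ and in $p'$ are $\tO(\e)$.}
\end{equation}
Both statements also hold with $m=1$.

\section{\sc Waves on the Boundary}

On $\Gamma$, let $Kh=\int G(\cdot,z')h\,ds'$ and $\cL=1-K$. Let $\langle\cdot,\cdot\rangle$ be the product of $L^2(ds)$. Put $e_{-1}=\Psi_x$ and $e_0=z\cdot\nabla\Psi$. Translating and dilating the identity $\psi_*=G\1_D$ gives
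\begin{equation}\label{zero}
\cL e_{-1}=0,\qquad\cL e_0=y,\qquad\langle e_{-1},y\rangle=0,\qquad\langle e_0,y\rangle=-3Z,\qquad\partial_sy=-e_{-1},
\end{equation}
where $Z=Z(D)$. Since $G$ is dilation invariant, $\int_Dz\cdot\nabla\psi_*=0$. Hence
\begin{equation}\label{poh}
\int_D\Psi=Z/2,\qquad E(D)=3Z/4 .
\end{equation}

Nondegeneracy of a Sadovskii patch was proved with computer assistance in \cite{dPMW}. We need it for the maximizer. The argument below uses coordinate multiples of an eigenfunction as test functions, in the spirit of Hersch and of Payne--P\'olya--Weinberger.

\begin{lem}\label{nondeg}
The kernel of $\cL$ in $L^2(ds)$ is spanned by $e_{-1}$. If $\langle h,y\rangle=0$, then $\langle\cL h,h\rangle\ge0$, with equality only for multiples of $e_{-1}$.
\end{lem}

\begin{proof}
On functions odd in $x$, $K$ acts by a positive kernel on $\Gamma\cap H_+$, with the positive eigenfunction $-e_{-1}$. By Schur's test, $\cL\ge0$ on odd functions, with kernel spanned by $e_{-1}$.

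Next, the Green function of $-\Delta+2y^{-2}$ on $H$ is
\[
G^1=\chi G-\frac1{2\pi}>0,\qquad\chi=\frac{(x-x')^2+y^2+y'^2}{2yy'}.
\]
Indeed $\chi$ is the cosh of the hyperbolic distance, and $2\pi G$ and $2\pi G^1$ are the Legendre functions $Q_0(\chi)$ and $Q_1(\chi)$. Let $K^1$ be the corresponding operator on $\Gamma$. The positive function $w=-yU_y$ satisfies $(-\Delta+2y^{-2})w=w\,ds+y^{-1}\1_D$. So $K^1w<w$, and by Schur's test $\langle K^1f,f\rangle<\langle f,f\rangle$ for $f\ne0$.

Suppose $h\ne0$ is real and even, with $Kh=h$. Then $\langle h,y\rangle=\langle\cL h,e_0\rangle=0$. Integrate the identity
\[
2xx'G+2yy'G^1=(|z|^2+|z'|^2)\,G-yy'/\pi
\]
against $h(z)h(z')$. We obtain
\[
\langle K(xh),xh\rangle+\langle K^1(yh),yh\rangle=\langle xh,xh\rangle+\langle yh,yh\rangle .
\]
Since $xh$ is odd, this contradicts the two inequalities just proved. This determines the kernel.

Let $h\in C_c^\infty(H)$ with $\langle h,y\rangle=0$, and let $D_t=\{\Psi+th>0\}$. Then $Z(D_t)=Z+o(t)$, and
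\[
E(D_t)-E(D)-\big(Z(D_t)-Z\big)=-\tfrac12t^2\langle\cL h,h\rangle+o(t^2).
\]
Maximality and scaling give $E(D_t)\le E(D)\,(Z(D_t)/Z)^{4/3}$. By \eqref{poh}, the left side is at most $o(t^2)$. So $\cL\ge0$ on $y^\perp$. In case of equality $\cL h=cy$, so $h-ce_0$ is in the kernel, and $c=0$ by \eqref{zero}.
\end{proof}

Small displacements of $\Gamma$ obey $\partial_\tau h=\cA h$, where $\cA=-\partial_s\cL$. We study this equation in $\mathcal H=L^2(m\,ds)$, with $m=e^{-2\sigma p}$.

\begin{lem}\label{waves}
The operator $\cA$ has finitely many nonzero imaginary eigenvalues, and they are semisimple. The sum of their eigenspaces has a real basis $e_1,\dots,e_N$, with $N\ge0$, such that
\begin{equation}\label{modes0}
|e_j|\les y\lambda^{5/4},\qquad\int e_j\,ds=\langle e_j,y\rangle=0,\qquad\langle\cL e_i,e_j\rangle=\delta_{ij}\qquad(i,j\ge1).
\end{equation}
There are $\theta_{-1},\dots,\theta_N\in C_c^\infty(H)$, supported in the collar, such that the operator
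\begin{equation}\label{loop}
h\mapsto\cA h-\sum_{i=-1}^N\langle h,\theta_i\rangle e_i
\end{equation}
generates an exponentially decaying semigroup on $\mathcal H$.
\end{lem}

\begin{proof}
In the variable $p$, $\partial_sK$ is a multiple of a truncated Hilbert transform plus an operator that passes Schur's test. So it is bounded on $\mathcal H$, and its symmetric part obeys \eqref{sym}. The term $-\partial_s$ contributes $-\sigma\int(dp/ds)\,m|h|^2ds$ to $\mathrm{Re}\,(\cA h,h)_{\mathcal H}$. Since $dp/ds\asymp\lambda\to\infty$ at the ends, $\cA$ is a compact perturbation of the generator of an exponentially decaying semigroup. Hence its essential growth bound is negative \cite[Ch.~V, \S3]{EN}, and it remains to find the eigenvalues $\mu$ with $\mathrm{Re}\,\mu\ge0$.

Let $\cA h=\mu h$ and $g=\cL h$. Then $h=Kh-\mu\cI h$, so $|h|\les e^{\sigma p}$. For $s\ge s_0$,
\[
h=Kh+g(s_0)e^{-\mu(s-s_0)}-\mu\int_{s_0}^se^{-\mu(s-s')}Kh\,ds' .
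\]
We have $K1\les1/\lambda$ and $\int ds/\lambda<\infty$. So for large $s_0$ this equation is solved by the same Neumann series in $e^{\sigma p}L^\infty$ and in $L^\infty$. Thus $h$ is bounded and $Kh\in L^1$. Multiplying $g_s=-\mu h$ by $\bar g$ and by $y$, and using \eqref{zero}, we get
\[
\tfrac12|g(s)|^2=-\mathrm{Re}\Big(\mu\int_{-\infty}^s\big(|h|^2-h\,\overline{Kh}\big)\Big),\qquad\mu\langle h,y\rangle=0 .
\]
If $\mathrm{Re}\,\mu>0$, then $h\in L^2$ and $g(+\infty)=0$. So $\langle\cL h,h\rangle=0$, and Lemma~\ref{nondeg} gives $g=0$, hence $h=0$. If $\mathrm{Re}\,\mu=0$, then $g(+\infty)=0$ because $\langle h,Kh\rangle$ is real. In that case
\[
h=Kh+\mu\int_s^\infty e^{-\mu(s-s')}Kh\,ds' .
\]
Near a corner, $G\le\frac1{2\pi}\log\frac{y+y'}{|y-y'|}$ and $ds=(\pi+o(1))\,|dy|/(y\log\frac1y)$. Hence $K$, restricted to a small neighborhood of the corner, has norm at most $\frac45+o(1)$ on $y(\log\frac1y)^{5/4}L^\infty$. Integration in $s$ from the corner has norm $o(1)$ on that space. Another Neumann series, at each end, gives $|h|\les y\lambda^{5/4}$.

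For imaginary $\mu\ne0$ we now have $\int h\,ds=0$, and $\cL$ is positive definite on the sum of the eigenspaces by Lemma~\ref{nondeg}. If $(\cA-\mu)h'=h$, pairing with $\cL h$ gives $\langle h,\cL h\rangle=0$. So $\mu$ is semisimple. For $\mu=0$, the kernel is spanned by $e_{-1}$, and $\cA e_0=e_{-1}$. If $\cA h'=e_0$, pairing with $y$ gives $\langle e_0,y\rangle=0$, which is false.

So $e_{-1},\dots,e_N$ span the range of the spectral projection $\Pi$ for $\mathrm{Re}\,\mu\ge0$. The operator $\cA-\Pi$ generates an exponentially decaying semigroup. This persists when the coefficient functionals of $\Pi$ are approximated by smooth ones with compact support.
\end{proof}

\section{\sc Leaking Dipoles}

Let $k$ be a function on $I_\e$ with $|k|\le cS$, where $c$ is small. By \eqref{corner} and \eqref{collar}, each leaf of the collar has exactly one point $z_k(p)$ where $\Psi+\e B+k(p)=0$. Let $D[k]$ be the region bounded by the wall, the part of $\Gamma$ below the first leaf, the curve $z_k$, and pieces of the first and last leaves. Put
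\[
\varphi_k=G_\e\1_{D[k]}-\psi_*,\qquad\cT(k)(p)=\varphi_k(z_k(p)),\qquad J=\big(\np(\Psi+\e B)\cdot\nabla p\big)^{-1}.
\]
The derivative of $\varphi_k(z)$ with respect to $k$, in the direction $n$, is
\begin{equation}\label{dphi}
\int G_\e(z,z_k(p'))\,n(p')\,J(z_k(p'))\,dp' .
\end{equation}
Fix a smooth function $q$ of the leaf, supported away from the corners, with $\langle q,e_{-1}\rangle\ne0$.

When we compare two values $\e,\e'$ with $|\e-\e'|\les\e^2$, we compare functions on their common leaves. The other leaves fill $p$-intervals of length $O(\e)$. They change integrals against $\cG$ by a relative amount $\tO(\e)$.

\begin{lem}\label{steady}
Let $\mathsf w=e^{(1-\sigma)p}$ for $p\le0$ and $\mathsf w=(1+p)^{-1/2}$ for $p\ge0$. There are $k_\e$ and $\nu_\e\in\R$, continuous in $\e$, with
\[
k_\e=\cT(k_\e)+\nu_\e q,\qquad|k_\e|\les\e\mathsf w,\qquad\nu_\e\lea\e^2 .
\]
If $|\e-\e'|\les\e^2$, then $k_\e-k_{\e'}\lea\e^2\mathsf w$.
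\end{lem}

\begin{proof}
Work in $\mathsf wL^\infty$, extending functions by zero, on a ball of radius $C\e$. There $|k|=o(S)$. By \eqref{maj} and the bound on $\partial_\e G_\e$, we have $|\cT(0)|\les\e\mathsf w$.

The part of $D[k]\triangle D$ at distance about $\rho$ from a corner has area $O(\e\rho^{1-\sigma})$ at the front and $O(\e/\lambda)$ at the rear. By \eqref{rules}, $|\nabla\varphi_k|\les\sqrt\e$, and $\nabla\varphi_k=o(\lambda\rho)$ on the collar. So $\cT'(k)$ is the operator \eqref{dphi} plus multiplication by $o(1)$. By \eqref{move} and smallness at the ends, $\cT'(k)\to K$ in norm as $\e\to0$, uniformly on the ball.

The operator $\cL$ is Fredholm of index zero on $\mathsf wL^\infty$, with kernel spanned by $e_{-1}$ and range $e_{-1}^\perp$. Hence $(k,\nu)\mapsto(\cL k-\nu q,\langle k,q\rangle)$ is invertible. The contraction principle gives $k_\e$ and $\nu_\e=O(\e)$, with $\langle k_\e,q\rangle=0$. Replacing $\e$ by $\e'$ changes $\cT(k)$ by $\tO(\e^2\mathsf w)$, which gives the last claim.

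To bound $\nu_\e$, let $\psi=G_\e\1_{D[k_\e]}$ and compute $\int_{D[k_\e]}\psi_x$ in two ways. By \eqref{G3} and \eqref{poh}, it equals
\[
\e\Big(E(D)-\int_Dx\Psi_x\Big)+\tO(\e^2)=\e\Big(E(D)+\int_D\Psi\Big)+\tO(\e^2)=\tfrac54\e Z+\tO(\e^2).
\]
It also equals $\oint(\psi-y)\,dy$ over $\partial D[k_\e]$. On the curve $z_{k_\e}$ we have $\psi-y=-\e B-\nu_\e q$, and the two end pieces give an error $\tO(\e^2)$. Moreover
\[
\oint B\,dy=\int_\Gamma B\,dy+\tO(\e),\qquad\int_\Gamma B\,dy=-\int_\Gamma y\,dB=-\int_D\nabla\cdot(yb)=-\tfrac54Z .
\]
The terms of order $\e$ cancel, and we are left with $\nu_\e(\langle q,e_{-1}\rangle+o(1))=\tO(\e^2)$.
\end{proof}

This cancellation is what selects $\beta=\frac34\e$, and with it the exponent $4/3$.

Let $\Gamma_\e$ be the curve $z_{k_\e}$. Give it the time parameter $s$ of the field $\np(\Psi+\e B+\varphi_{k_\e}+\nu_\e q)$, and write $ds=J_\e\,dp$. Let $K_\e$ and $\cI_\e$ be the analogues of $K$ and $\cI$ for $\Gamma_\e$ and $G_\e$. Transplant $e_j$ to $\Gamma_\e$ along the leaves, set it equal to zero in the neck, and call the result $\tilde e_j$.

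\begin{lem}\label{modes}
There are real functions $h=(h_1,\dots,h_N)$ on $\Gamma_\e$ and bounded real matrices $M_\e$, continuous in $\e$, such that $g=h-K_\e h$ satisfies
\[
\partial_s(A\cdot g)=-(M_\e A)\cdot h\qquad(A\in\R^N),
\]
and
\begin{gather}
\int|h_j-\tilde e_j|\,ds\lea\sqrt\e,\qquad
|h|+|g|\les y^{1-\sigma}+\tO(\sqrt\e)\1_{p>0}\lea S^{1/2},\label{hsize}\\
|g|\les\sqrt\e\,L^{-1/4}\quad\text{in the neck.}\label{leak}
\end{gather}
If $|\e-\e'|\les\e^2$, then $h$, $g$, $M_\e$ and $\log J_\e$ change by $\tO(\e)$.
\end{lem}

The logarithmic gain in \eqref{leak} is essential. It says that an oscillation loses less energy through the neck than it gains from erosion.

\begin{proof}
Work in $\mathcal X=L^1(e^{-\sigma p}ds)$. There $K_\e\to K$ and $\cI_\e\to\cI$ in norm. Hence $\mathcal R_\e=(1-K_\e+\cI_\e)^{-1}\cI_\e$ converges in norm to a compact operator $\mathcal R_0$. Iterating \eqref{maj} shows that generalized eigenfunctions of $\mathcal R_0$ with nonzero eigenvalue lie in $\mathcal H$, where $\mathcal R_0=(1-\cA)^{-1}$. So $\mathcal R_\e$ has a real $N$-dimensional spectral subspace near the span of $e_1,\dots,e_N$. For a basis $h$ of this subspace, $A\cdot g=-\cI_\e((M_\e A)\cdot h)$ with a suitable $M_\e$. We normalize the basis by requiring that $h_j$ and $e_j$ have the same integrals against $\theta_1,\dots,\theta_N$.

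Let $e$ be an eigenfunction from Lemma~\ref{waves}, with eigenvalue $\mu\ne0$. We claim that
\begin{equation}\label{quasi}
\|(1-K_\e+\mu\cI_\e)\tilde e\|_{\mathcal X}\les\rho_2^{1+\sigma}L^{1/4}.
\end{equation}
On the rear half, outside the neck, $\Gamma_\e$ is within $O(\e/(\lambda\rho))$ of $\Gamma$. By \eqref{rules} and \eqref{move}, the relative errors in $J_\e$ and in the kernel are $O((\rho_2/\rho)^{3/2})$ there. They contribute
\[
\int_{\rho\gtrsim\rho_2}\rho^{1+\sigma}(\rho_2/\rho)^{3/2}\lambda^{5/4}\,ds\les\rho_2^{1+\sigma}L^{1/4}.
\]
On the front half the relative errors are $\tO(\e/y)$. Together with the truncation at $\rho_1$ they contribute $\tO(\rho_1)$. The omitted rear part of $e$ has $\int|e|\,ds\les\rho_2L^{1/4}$ and lies where the weight is $O(\rho_2^\sigma)$. In the neck, $|\cI_\e\tilde e|\les\rho_2L^{1/4}$ because $\int e\,ds=0$, and
\[
\int_{\rm neck}|K_\e\tilde e|\,ds\les\frac{\rho_2}L\int\frac{|\tilde e|}y\,ds\les\rho_2L^{1/4}.
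\]
This proves \eqref{quasi}. The operator $\mathcal R_\e-(1-\mu)^{-1}$ is uniformly invertible on the complementary spectral subspace, so
\begin{equation}\label{close}
\|h_j-\tilde e_j\|_{\mathcal X}\les\rho_2^{1+\sigma}L^{1/4}.
\end{equation}
This gives the first part of \eqref{hsize}. The pointwise bound follows at the rear from $h=g+K_\e g+K_\e^2h$, since $K_\e^2$ has a bounded kernel. At the front it follows from smallness at the ends in $e^{(1-\sigma)p}L^\infty$.

By \eqref{close}, $|g|\les\rho_2L^{1/4}$ at the start of the neck. Let $Y=\int_{\rm neck}|h|\,ds$. By \eqref{close} and \eqref{maj}, $\int_{\rm neck}|K_\e h|\,ds\les\rho_2L^{1/4}+Y/L$. The neck has $s$-length $O(1)$, because $\lambda\asymp L$ there, and $|g_s|\les|g|+|K_\e h|$. Gronwall's inequality gives
\[
\sup_{\rm neck}|g|+Y\les\rho_2L^{1/4}+Y/L,
\]
which proves \eqref{leak}.

Finally, by Lemma~\ref{steady} the curves $\Gamma_\e$ and $\Gamma_{\e'}$ are within $\tO(\e y)$ of each other. By \eqref{rules} and \eqref{move}, $\log J_\e$ changes by $\tO(\e)$, and $h$ solves the equations for $\e'$ up to $\tO(\e)$. The argument for \eqref{close} and \eqref{hsize} then gives the last claim.
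\end{proof}

Put $n=hJ_\e/J$, evaluated on $\Gamma_\e$. We replace $k_\e,n,h,g,M_\e$, leaf by leaf, by their smooth averages over $|\e'-\e|\le\e^2$, and keep the same names. This changes $k_\e$ by $\tO(\e^2)$ and the others by $\tO(\e)$. The derivative $\e^2\partial_\e$ of each is bounded by the same amount. (The leaves at the two ends are again negligible.) We regard all these as functions constant on leaves.

For $|A|\le A_*:=\e^{0.99}$, our approximate solution is
\[
k=k_\e+A\cdot n,\qquad\Phi=G_\e\1_{D[k]}-y+\e B+A\cdot g,\qquad v^a=\np(G_\e\1_{D[k]}-y)+\e b .
\]
Let $\Phi_0$ denote $\Phi$ with $A=0$. We call the leaf $\gamma=-3\rho_3$ the \emph{exit}. The \emph{inner collar} is the part of the collar between $y=2\rho_1$ and the exit.

\begin{lem}\label{approx}
Suppose $|\e_\tau|\les\e^2$ and $|A_\tau|\les A_*$. In the inner collar, $\nabla\Phi=\nabla\Psi+o(\lambda\rho)$; on $\partial D[k]$ we have $\Phi=\tO(A_*^2)$; and
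\begin{equation}\label{resid}
(\partial_\tau+v^a\cdot\nabla)\Phi=(A_\tau-M_\e A)\cdot h+\tO\big(A_*^2+\e^{0.01}|\Phi|\big).
\end{equation}
Moreover $\Phi_0=\tO(\e^2)$ on $\partial D[k_\e]$, and $\partial_\tau\Phi_0=\tO(\e^2)$.
\end{lem}

\begin{proof}
By \eqref{hsize}, $z_k$ is obtained from $\Gamma_\e$ by a displacement $\delta y$ with $\delta\lea A_*S^{-1/2}\les\e^{0.01}$. By \eqref{rules}, $\nabla(\varphi_k-\varphi_{k_\e})\lea A_*$. Also $\nabla(A\cdot g)\lea A_*S^{1/2}/\rho$. This gives the first claim.

Let $z$ be a point of the collar at distance $\delta_zy$ from $\Gamma_\e$ along its leaf. By \eqref{move}, and since $I_\e$ has length $O(L)$,
\begin{equation}\label{single}
\text{the integral \eqref{dphi} equals }\ (K_\e h)(p(z))+\tO\big(A_*+S^{1/2}\delta_z\big).
\end{equation}
On $\partial D[k]$ we have $\Phi=\cT(k)-k+A\cdot g$. By the definition of $n$, $(1-\cT'(k_\e))n=h-K_\e h=g$, up to the errors of averaging. By \eqref{single} and the log-Lipschitz bound for $\nabla\varphi_{k_\e}$, the remainder in the linearization is $\tO(A_*^2)$. This gives the second claim, and with it $\delta_z\lea A_*S^{-1/2}+|\Phi(z)|/S$.

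By \eqref{single}, $\partial_\tau\Phi=A_\tau\cdot h+\tO(A_*^2+A_*S^{1/2}\delta_z)$. Next,
\[
v^a\cdot\nabla\Phi=\np(\Phi-A\cdot g)\cdot\nabla(A\cdot g)+\e\,b^\circ\cdot\nabla\Phi .
\]
The first term is $\partial_s(A\cdot g)=-(M_\e A)\cdot h$, up to the same error. The second is $\e\,\tO(A_*+|\Phi|)$. Outside the neck this follows from $|b^\circ|\les|\Psi|/(\lambda\rho)$. In the neck it holds because $b^\circ$ is horizontal and $\rho|\Phi_x|\lea\e$. Since $S^{1/2}\gtrsim\rho_1$, we obtain \eqref{resid}. The claims on $\Phi_0$ follow from Lemma~\ref{steady} and \eqref{dphi}.
\end{proof}

\section{\sc Comparison with a True Solution}

Let $\zeta=\min(1,3+\gamma/\rho_3)$ near the rear corner and $\zeta=1$ elsewhere, so that $\zeta=0$ at the exit. We first define two thin sets in which $\xi$ may take any value in $[0,1]$.

The \emph{strip} $\cS$ is the part of the inner collar where
\[
|\Phi|\le\delta_*:=\e^{1.28}\big(p-\log\rho_1+2-\zeta^{1/3}\big).
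\]
Near the front we intersect it with the cone $|\iota|\le y+\rho_1$, and we add the \emph{tip} $y\le2\rho_1$ of that cone.

The \emph{wall layer} $\cW$ is the set $y\le\e^{C_2}W(x)$ between the exit and the cone, where
\[
W(x)=\exp\Big(C_1\Big|\int_{-\ell}^x\1_{|x'+\ell|\ge\rho_2}\,\frac{\log(2+1/d(x'))}{\lambda\rho}\,dx'\Big|\Big).
\]
Here $d(x)$ is the distance from $(x,0)$ to the union of the collar, the cone and the exit. Apart from integrable singularities at the two ends, $\log(2+1/d)\les\lambda$. So $W$ is at most a power of $1/\e$. We take $C_1$ large, and then $C_2$ so large that $\cW$ has thickness at most $\e^{10}$.

\noindent{\bf Initial data.} Take $R(0)=1$, $a(0)=\e_0$ small, and $|A(0)|\le\frac34A_*(0)$. Let $\varsigma=\e_0^{C_2+1}$. Cut $D[k]$ at distance $2\varsigma$ beyond the exit, remove $y\le2\varsigma$, and mollify the indicator function at scale $\varsigma$. The odd extension of the result is $\xi(\cdot,0)$. It is smooth and compactly supported, and it depends continuously on $A(0)$.

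\noindent{\bf The frame.} For the resulting global solution, define $R,a,A$ by the locally Lipschitz system of ordinary differential equations
\begin{equation}\label{mod}
V=1+V_\infty-d_{-1},\qquad\beta=\tfrac34\e+d_0,\qquad A_\tau=M_\e A+(d_1,\dots,d_N).
\end{equation}
Here $d_i=\int(\xi-\1_{\Phi>0})\,\theta_i\,dz$ and $V_\infty=\partial_yG_\e(\chi_0\xi)(0)$, where $\chi_0(x)$ is a smooth cutoff equal to $1$ for $x\le-\ell-2$ and to $0$ for $x\ge-\ell-1$.

Let $f=\xi-\1_{\Phi>0}$ in the inner collar and $f=0$ elsewhere. Put
\[
Q=\int m\zeta^2|f||\Phi|\,dz,\qquad\eta=L^{5/4}\rho_1^{2-\sigma},\qquad\text{so that }\ \e^{1.96}\le\eta\lea\e^{1.96}.
\]
Let $[f](p)=\int|f|\,|d\Phi|$, taken over a leaf. Since $|f|\le1$, we have $[f]^2\le4\int|f||\Phi|\,|d\Phi|$. Hence
\begin{equation}\label{line}
\int m\zeta^2[f]^2\,ds\les Q .
\end{equation}
By Lemma~\ref{approx}, $Q(0)=o(\eta^2)$.

In this section we consider a time interval $[0,\tau_1]$ on which
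\begin{equation}\label{boot}
|A|\le A_*,\qquad Q\le\eta^2 .
\end{equation}
The symbol $o(\cdot)$ refers to $\e_0\to0$, uniformly in $\tau$, $\tau_1$ and $A(0)$. By \eqref{line}, $|d_i|\les\eta$. Write $\xi=\xi^h+\xi^t$. The \emph{tail} $\xi^t$ is carried by the particles that have crossed the exit or started beyond it, and $\xi^h$ is the \emph{head}.

\begin{lem}\label{confine}
Outside $\cS\cup\cW$, $\xi^h$ is the indicator function of the part of $D[k]$ before the exit. Particles of the tail have $v_1\le-c_0\rho_3$ as long as $\e x\ge-\frac18$. Also $V_\infty\lea\e$.
\end{lem}

\begin{proof}
These statements hold at $\tau=0$. Assuming them up to time $\tau$, we recover the last two with room to spare. We also show that particles on the lateral boundary of $\cS\cup\cW$ move strictly into that set. A particle can then leave $\cS\cup\cW$ only through the exit, and none returns through the exit. So the first statement persists as well, and the lemma follows by continuity.

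\emph{Step 1: the speed of the tail.} By \eqref{mod},
\begin{equation}\label{ode}
\e_\tau=-\tfrac74\e^2+O(\e\eta),\qquad\partial_\tau\log(R^3a^4)=O(\eta).
\end{equation}
So $R^3a^4$ varies only by a factor $1+o(1)$. The total energy in the moving frame is therefore $E(D)+o(1)$, and so is the energy of $\xi^h$ alone. Since $G_\e>0$, the energy of $\xi^t$, and of any part of it, is $o(1)$. As $0\le\xi\le1$, interior elliptic estimates give $\nabla G_\e\xi^t=o(1)$ in $|\e x|\le\frac18$.

Mass crosses the exit at a rate $\tO(\e)$ and at height $\tO(\e)$. Let $X_*=c\rho_3/\e$ with $c$ small. For $1\le X\le X_*$, the part of the tail in $x\ge-X$ was shed within the last $O(X/\rho_3)$ units of time. So it has mass $\tO(\e X)$ and height $\tO(X)$. The part in $x\le-X_*$ has bounded energy. In $x\ge-X_*/2$ it therefore induces a velocity $O(1/X_*)=\tO(\e)$, with gradient $\tO(\e^2)$. Hence $V_\infty\lea\e$, and $v=\np\Psi+O(\e^{0.4})$ on bounded sets.

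By Lemma~\ref{shape}, $\Psi_y\le U(x,0)\le-c\min(1,|\iota|)$ for $x\le-\ell$, and $U(x,0)\to-1$ as $x\to-\infty$. Also $\Psi_x>0$ there, so tail particles stay at bounded height while $x$ is bounded. The drift adds at most $\e|x|/3$ to $v_1$. This proves the bound on $v_1$.

\emph{Step 2: the field of the tail.} We claim that
\begin{equation}\label{imp}
\int_{x\ge-X}y\,\xi^t\lea\e^2X^3\qquad(1\le X\le X_*/8).
\end{equation}
Let $\chi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on $[1,\infty)$. For $\tau'\le\tau$ use the weight
\[
\chi_X=\chi\big((x+2X-c_0\rho_3(\tau-\tau'))/X\big).
\]
It does not increase along tail particles, and it vanishes on the tail when $\tau-\tau'\ge2X/(c_0\rho_3)$. The derivative of $\int\chi_Xy\xi^t$ is at most $\tO(\e^2)+\int\chi_X\xi^tv_2$. We bound the parts of $v_2$ in turn.

The term $\beta y$ contributes $\tO(\e^2X^2)$. By the last inequality in \eqref{G2}, the head induces an upward velocity at most $\tO(\e)$. (The exit is slanted, but where this matters $y\lea\e$.) The tail in $x\le-4X$ induces a velocity $\tO(\e)$. The remaining self-interaction has, after symmetrization, a kernel $O(1+\e G)$ by \eqref{G1} and \eqref{G2}, so it contributes $\tO(\e^2X^2)$. Integrating in time proves \eqref{imp}.

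By \eqref{G1}, \eqref{imp} and interior estimates, the velocity induced by $\chi_0\xi$ near the head is $(V_\infty,0)+\tO(\e^2)$, with vertical component $\tO(\e^2y)$.

\emph{Step 3: the velocity near the head.} Write
\[
v=v^a+u_f+v^d+v^r,\qquad u_f=\np G_\e f,\qquad v^d=d_{-1}(1+\e x,0)+d_0z .
\]
Then $v^r+V_\infty(1+\e x,0)$ is induced by $\xi-\1_{D[k]}-f$. This difference has four parts:
\begin{enumerate}
\item[(i)] the tail, and the part of $D[k]$ beyond the exit;
\item[(ii)] a part in the tip of the cone;
\item[(iii)] the layer between $\partial D[k]$ and $\{\Phi=0\}$;
\item[(iv)] a part in $\cW$, which is negligible in the inner collar.
\end{enumerate}
By Step 2 and \eqref{G1}, the velocity of (i), less $V_\infty(1+\e x,0)$, is $\tO(\min(\e^{1/2},\e^2\zeta^{-2}))$. Its vertical component is $\tO(y\min(1,\e^2\zeta^{-3}))$. The velocities of (ii) and (iii) are $O(\rho_1^3/\rho^2)$ and $\tO(A_*^2/\rho)$. So in the inner collar
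\begin{equation}\label{rest}
|v^r\cdot\nabla\Phi|\les\lambda\rho_1^3/\rho+\tO\big(A_*^2+\e\min(1,\e^2\zeta^{-3})\big).
\end{equation}

We turn to $u_f$. Use \eqref{line} where $\zeta\ge\e^{1/2}$, and $[f]\le2\delta_*$ elsewhere. This gives $\|f\|_1\le\e^{1.7}$. At distance about $\rho$ from the front corner, $f$ has mass $O(\rho^\sigma\eta\lambda^{-1/2})$. By \eqref{rules} and the choice of $\eta$, it follows that $|u_f|\les L^{3/4}\rho$ near the front, and $|u_f|\les\e^{0.85}$ everywhere. Consequently
\begin{equation}\label{vel}
v=\np\Psi+o(\lambda\rho)
\end{equation}
near the head, wherever $\rho\gtrsim\rho_1$ at the front and $\rho\gtrsim\rho_2$ at the rear.

We need a better bound in the inner collar. Within distance $c\rho\zeta$ of a point, the integral of $|f|$ times the distance to $\{\Phi=0\}$ is $\tO(\eta^2/(\rho\zeta^2))$. Split this part of $f$ at distance $(\eta^2/(\rho\zeta^2))^{1/3}$ from that curve, and apply \eqref{rules}. Its contribution to $u_f\cdot\nabla\Phi$ is $\tO((\eta/\zeta)^{2/3})$. The remainder of $f$ contributes $\tO(\min(\e^{1.7}/\zeta,\e^{1.28}))$. Together with \eqref{resid} and \eqref{rest}, this gives
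\begin{equation}\label{slow}
|D_\tau\Phi|\le\e^{1.3}\zeta^{-2/3}\qquad\text{in }\cS,\text{ outside the tip}.
\end{equation}

\emph{Step 4: the strip.} By \eqref{collar} and \eqref{vel}, $D_\tau\delta_*\gtrsim\e^{1.28}\zeta^{-2/3}$. By \eqref{slow}, particles on $|\Phi|=\delta_*$ move into $\cS$. On the sides of the cone, which bound $\cS$ only where $\rho\le\e^{0.6}$, we have $D_\tau(|\iota|-y)<0$ by \eqref{corner} and \eqref{vel}.

\emph{Step 5: the wall layer.} Let $z$ be on the top of $\cW$. In the half disc of radius $d(x)$ about $(x,0)$, we have $\xi=1$ outside $\cW$. By symmetry the full half disc contributes $O(y)$ to $v_2(z)$. By \eqref{G1}, so does its intersection with $\cW$, whose thickness is comparable to $y$ within distance $\e^2$ of $z$. Using \eqref{G1} and Step 2 outside the half disc, we get
\[
|v_2|\les y\log(2+1/d(x)),
\]
with a constant independent of $C_1$ and $C_2$. Where $|x+\ell|\ge\rho_2$, $v_1$ points away from the rear corner and $|v_1|\gtrsim\lambda\rho$. So the particle moves into $\cW$ if $C_1$ is large.

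Where $|x+\ell|\le\rho_2$, we have $d(x)\gtrsim\rho_2$. Outside the disc of radius $2\rho_2$ about the corner, $D$ contributes $-\lambda_0(\rho_2)+O(1)$ to $v_2/y$. The difference $\xi-\1_D$ has mass $O(\e/\lambda)+\tO(A_*\rho+\e^{1.28})$ at distance about $\rho\le1$ from the corner, so it contributes $O(1)$. Thus $v_2\le-cLy$, and the particle again moves into $\cW$.

In Steps 4 and 5, the slow change of $\e$ affects the boundaries by a negligible amount.
\end{proof}

\begin{lem}\label{damp}
We have $Q=o(\eta^2)$.
\end{lem}

\begin{proof}
Note that $|f||\Phi|=\Phi_+-\xi\Phi$, and that $f$ is supported in $\cS$. The flux of $Q$ through $y=2\rho_1$ is $O(L^2\rho_1^{4-2\sigma})=o(\eta^2)$. By \eqref{vel}, $D_\tau m\le-c\lambda m$ and $D_\tau\zeta\le0$. Therefore
\[
Q_\tau\le-c\int\lambda m\zeta^2|f||\Phi|-\int m\zeta^2f\,D_\tau\Phi+o(\eta^2).
\]
Insert \eqref{resid} and \eqref{rest}. The right side of \eqref{rest}, times $\zeta$, has norm $o(\eta)$ in $L^2(m\,ds)$. The coefficients of the $d_i$ are bounded in that space, by \eqref{hsize}. The term $u_f\cdot\nabla(A\cdot g)$ contributes $\tO(\eta^{3/2}A_*)=o(\eta^2)$, since $u_f\lea\eta^{1/2}$ by \eqref{rules}, \eqref{line} and the thinness of $\cS$ where $\zeta<1$. So
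\[
Q_\tau\le-c\int\lambda m\zeta^2|f||\Phi|+T+C\eta\sum|d_i|+o(\eta^2),
\]
where, with $\cV=m\np(\Phi-A\cdot g)$,
\[
T=\frac12\iint ff'\,\big(\zeta^2\cV\cdot\nabla_zG_\e+\zeta'^2\cV'\cdot\nabla_{z'}G_\e\big).
\]
By \eqref{symend}, pairs with $\zeta\zeta'<1$ contribute $\tO(\e\,\|\zeta[f]\|_2\|[f]\|_2)=\tO(\e^{2.28}\eta)$. By \eqref{sym}, the other pairs with $|p|+|p'|\ge P$ contribute $O(P^{-1/2})\int\lambda m\zeta^2[f]^2ds$, which is absorbed for large fixed $P$. Let $T_P$ be what remains, defined with a smooth cutoff. Then
\begin{equation}\label{Qineq}
Q_\tau\le-cQ+T_P+C\eta\sum|d_i|+o(\eta^2).
\end{equation}

Suppose the lemma fails. Then there are solutions with $\e_0\to0$, and times $\tau_n$, at which $Q\ge c'\eta^2$. Shift $\tau_n$ to $0$ and divide $f$ by $\eta(\tau_n)$. For $\theta\in C_c^\infty(H)$ supported in the collar,
\[
\frac d{d\tau}\int f\theta=\int f\,\nabla\cdot(\theta v)-\int_{\Phi=0}\theta\,D_\tau\Phi\,\frac{|dz|}{|\nabla\Phi|}.
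\]
In the last integral, $u_f\cdot\nabla\Phi$ is a tangential derivative of $G_\e f$, which we move onto $\theta$. The right side is then $O(\eta)$. Along a subsequence, $f/\eta$ therefore converges weakly on compact subsets of $H$, locally uniformly in time, to a measure $h^\infty ds$ on $\Gamma$. By \eqref{line}, $h^\infty$ is bounded in $\mathcal H$. By \eqref{resid}, \eqref{mod} and \eqref{rest}, it solves
\[
\partial_\tau h^\infty=-\partial_s(h^\infty-Kh^\infty)-\sum_i\langle h^\infty,\theta_i\rangle e_i
\]
weakly. This is a transport equation with a bounded perturbation, so $h^\infty$ is an orbit of the semigroup of \eqref{loop}. Either it is bounded on $(-\infty,0]$, or it starts from zero at a finite time. In both cases $h^\infty=0$.

Hence $d_i=o(\eta)$ at each time. Also $T_P=o(\eta^2)$: its kernel converges uniformly away from $p=p'$, and a neighborhood of $p=p'$ contributes little, by \eqref{sym} and \eqref{line}. Integrate \eqref{Qineq} over a long interval ending at $\tau_n$, or from the initial time if $\tau_n$ is bounded. We get $Q=o(\eta^2)$ at $\tau_n$, a contradiction.
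\end{proof}

The terms $d_j$ in \eqref{mod} are too large for us to read off the growth of $A$. We use a relative energy instead. Let $f_1=\xi-\1_{\Phi_0>0}$ and $\vartheta=\zeta^2$ in the inner collar, and let both vanish elsewhere. Put
\[
\hat f=\vartheta f_1,\qquad\varphi=G_\e\hat f,\qquad\cE=-\int\hat f\,\big(\Phi_0+\tfrac12\varphi\big).
\]

\begin{lem}\label{exit}
We have $\cE=\frac12|A|^2+o(A_*^2)$ and $\cE_\tau=\e\,\cE+o(\e A_*^2)$.
\end{lem}

\begin{proof}
The function $f_1$ is the sum of $f$ and a layer whose signed width, measured by $\Phi_0$, is $A\cdot h+\tO(A_*^2)$. Let $e=\sum_{j\ge1}A_je_j$. By \eqref{hsize}, \eqref{line} and \eqref{maj},
\begin{equation}\label{parts}
-\int\hat f\,\Phi_0=\tfrac12\langle e,e\rangle+o(A_*^2),\qquad\int\hat f\varphi=\langle Ke,e\rangle+o(A_*^2).
\end{equation}
Small neighborhoods of the corners contribute a small multiple of $A_*^2$ to these integrals. The first claim follows from \eqref{modes0}. We also record that
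\[
\|\hat f\|_1\lea A_*,\qquad\varphi\lea A_*\ \text{ in the collar},\qquad\nabla\varphi\lea\e^{0.98},\qquad\varphi\lea\e^{0.98}y .
\]

Let $ds$ now denote the measure $|dz|/|\nabla\Phi_0|$ on $\{\Phi_0=0\}$, so that $D_\tau f_1=-(D_\tau\Phi_0)\,ds$. Put
\[
v^1=v-\np(\Phi_0+\varphi),\qquad\mathcal N=\partial_\tau\Phi_0+v^1\cdot\nabla\Phi_0 .\]
When we differentiate $\cE$, the terms $\hat f\,\np\varphi\cdot\nabla\Phi_0$ and $\hat f\,\np\Phi_0\cdot\nabla\varphi$ cancel, as in Arnold's identity. We are left with
\begin{align}
\cE_\tau={}&-\int\mathcal N\,(\hat f\,dz-\vartheta\varphi\,ds)-(\nabla\cdot v)\int\hat f\,(\Phi_0+\varphi)-\int\hat f\,v^1\cdot\nabla\varphi\notag\\
&-\int f_1(\Phi_0+\varphi)\,D_\tau\vartheta+\frac12\int\varphi^2\,\partial_s\vartheta\,ds+\tO(\e^2A_*^2).\label{arnold}
\end{align}
Here $v^1=\e b^\circ+v^d+v^r_0+v^c$. The field $v^r_0$ is as in Step 3 of Lemma~\ref{confine}, with $\e^2$ in place of $A_*^2$. The field $v^c$ is induced by $(1-\vartheta)f_1$, so $v^c\lea\e^{1.28}$. Since $\e A_*^2=\e^{2.98}$, any term $\tO(\e^{2.99})$ is negligible.

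\emph{The main terms.} By \eqref{bprime}, $|b^\circ\cdot\nabla\Phi_0|\les|\Phi_0|+\tO(\e)$ in the collar. On compact parts of the support of $\hat f$ away from the corners,
\[
b^\circ\cdot\nabla\Phi_0=\big(\tfrac12+o(1)\big)\Phi_0+\tO(\e),
\]
because $b^\circ$ vanishes on $\Gamma$ and has divergence $\frac12$. Also $\nabla\cdot v=\frac12\e+O(\eta)$. By \eqref{parts}, these terms give
\[
-\frac\e2\int\hat f\,\Phi_0-\frac\e2\int\hat f\,(\Phi_0+\varphi)+o(\e A_*^2)=\e\,\cE+o(\e A_*^2).
\]

\emph{The other parts of $\mathcal N$.} The terms $\partial_\tau\Phi_0$ and $v^r_0\cdot\nabla\Phi_0$ contribute $\tO(\e^2A_*)$. For the part $\lambda\rho_1^3/\rho$ of \eqref{rest}, we use that $\hat f$ has mass $\tO(A_*\rho+\eta)$ at distance about $\rho$ from a corner.

The term $\int\hat f\,v^c\cdot\nabla\Phi_0$ is a quadratic form in $f_1$, with the factor $\vartheta(z)(1-\vartheta(z'))$. After symmetrization, \eqref{symend} bounds it by $\tO(\e\cdot\e^{1.28}A_*)$. The term $\int\vartheta\varphi\,v^c\cdot\nabla\Phi_0\,ds$ is $\tO(\e^{3.26})$, because $\varphi\lea\e^{1.98}$ where $\gamma\le-\rho_3$ and $v^c\lea\e^{2.28}$ elsewhere.

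For $v^d$, let $Y_{-1}=(1+\e x)\partial_x\Phi_0$ and $Y_0=z\cdot\nabla\Phi_0$. The contribution is
\[
-\sum_{i=-1,0}d_i\int\hat f\,\big(Y_i-G_\e(\vartheta Y_i\,ds)\big).
\]
Use $Y_i\lea y$ where $y\le\e^{1/5}$, and \eqref{move} elsewhere. This shows that the bracket equals $\cL e_i+\tO(\e^{1/5})$ on the support of $\hat f$, where $\cL e_i$ is $0$ or $y$. By \eqref{modes0} and \eqref{hsize}, $\int y\hat f\lea A_*\e^{1/5}$. So the contribution is $\tO(\eta A_*\e^{1/5})$, which is negligible.

\emph{The third term of \eqref{arnold}.} On the support of $\hat f$ outside the neck, $b^\circ\lea\sqrt\e$. In the neck, $\hat f$ has mass $\tO(A_*\sqrt\e)$. With the bounds on $v^d$, $v^r_0$ and $v^c$, this gives $\int|\hat f||v^1|\lea\e^{2.2}$. So the term is $\tO(\e^{3.18})$.

\emph{The flux terms.} At $y=2\rho_1$ they are $\tO(\rho_1^4)$. Where $\zeta<1$, those containing $\varphi$ are $\tO(\e^{3.26})$. There remains $\int|f_1||\Phi_0|\,D_\tau\zeta^2$. Where $\zeta<1$, the estimate \eqref{leak} gives
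\[
\Phi-\Phi_0=A\cdot g+\tO(\e A_*)=O\big(A_*\sqrt\e\,L^{-1/4}\big).
\]
So on each such leaf,
\[
\int|f_1||\Phi_0|\,|d\Phi_0|\les\e A_*^2L^{-1/2}+\int|f||\Phi|\,|d\Phi| .
\]
We have $\int|D_\tau\zeta^2|\,ds\les1$, and $\int\zeta|f||\Phi|\lea\eta\,\e^{1.28}$ by the Cauchy--Schwarz inequality. So this term is $O(\e A_*^2L^{-1/2})$, and the lemma is proved.
\end{proof}

\section{\sc Proof of the Theorems}

We first recall why the upper bounds of \cite{LJ,SWZ,EY} hold. Let $u^0\in\mathcal F_0$. Then $\xi$ is bounded and the solution is global \cite{UY,SY}. By symmetry, a ball of radius $d\le\frac12$ at distance $r\ge1$ from the axis contains energy $O(d/r)$. Interior estimates give $|u|\les r^{-1/2}d^{-1}+rd$ at its center. Choosing $d=\frac12r^{-3/4}$, we get
\begin{equation}\label{upper}
|u|\les(1+r)^{1/4};
\end{equation}
for $r\le1$ this follows by taking $d=\frac12$. A particle starting at radius $r_0$ therefore has $r\les r_0+(1+t)^{4/3}$. Since $|\omega|=r|\xi|$, we obtain $\|\omega(t)\|_\infty\les(1+t)^{4/3}$.

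\begin{proof}[Proof of Theorem 1]
Fix a small $\e_0$. By Lemma~\ref{damp} and continuity, \eqref{boot} holds as long as $|A|\le A_*$. If $N=0$, it holds for all time.

Suppose $N\ge1$, and let $\tau^*\in[0,\infty]$ be the first time at which $\cE\ge\frac14A_*^2$. By Lemma~\ref{exit}, $|A|\le\frac34A_*$ up to time $\tau^*$. So \eqref{boot} holds up to that time and slightly beyond it. By Lemma~\ref{exit} and \eqref{ode}, $\cE/A_*^2$ is strictly increasing whenever it is at least $\frac18$.

Suppose $\tau^*$ is finite for every $A(0)$ in the ball $|A(0)|\le\frac34A_*(0)$. Then $\tau^*$ depends continuously on $A(0)$, and $A(\tau^*)\ne0$. On the boundary sphere $\cE(0)=(\frac9{32}+o(1))A_*^2$, so $\tau^*=0$ there. Thus
\[
A(0)\mapsto\tfrac34A_*(0)\,A(\tau^*)/|A(\tau^*)|
\]
retracts the ball onto its boundary, contrary to Brouwer's theorem. Hence there is a choice of $A(0)$ for which \eqref{boot} holds for all $\tau\ge0$.

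For this solution, \eqref{ode} shows that $\e\to0$ and that $R^3a^4$ tends to a limit $\kappa_0^4>0$. Since $V\to1$,
\[
\frac{dR}{dt}=RaV=(\kappa_0+o(1))\,R^{1/4}.
\]
So $t\to\infty$ with $\tau$, and
\[
R\sim(3\kappa_0t/4)^{4/3},\qquad a\sim\frac4{3t},\qquad\e\asymp t^{-7/3}.
\]
By Lemma~\ref{confine}, $\xi$ vanishes for $r\ge R+Ca$ and equals $1$ in the interior of the head. Hence $\|\omega\|_\infty\sim R$. The same lemma and its Step 1 give $\|\xi-\1_D\|_{L^1}\lea A_*$ on bounded sets, which proves (b).

On bounded sets, $\nabla\psi=\nabla\psi_*+O(\e^{0.4})$. So $\|u\|_\infty\gtrsim Ra\asymp t^{1/3}$. The reverse bound follows from \eqref{upper} for $r\le2R$. For $r\ge2R$ the flow is irrotational, so $u$ is bounded by the energy. This proves (a).

Finally, the total energy in the moving frame is $E(D)+o(1)$ as $\e_0\to0$. A large fixed half disc contains all but a fraction $\delta_0/2$ of the energy of $\psi_*$. This proves (c).
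\end{proof}

\begin{proof}[Proof of Theorem 2]
The upper bound was proved above. In either of the spaces $\mathcal F$ and $\mathcal F_0$, let $\mathcal O_n$ be the set of data whose solution exists up to some time $t>n$ at which
\[
\Lambda(t)\|\omega(t)\|_\infty>n\,t^{4/3}\qquad\text{and}\qquad\Lambda(t)\|u(t)\|_\infty>n\,t^{1/3}.
\]
This set is open, by continuous dependence on the data. We show that every datum $u^0$ with a global solution $u$ lies in its closure.

Let $\tilde u$ be the solution of Theorem~1. Its vorticity is smooth and compactly supported, so $\tilde u(\cdot,0)\in\mathcal F_0$. For $\alpha>0$, the field $\tilde u_\alpha=\alpha\tilde u(\cdot,\alpha t)$ is again a solution. Since $\Lambda\to\infty$, it satisfies the two inequalities at some time $T>n$. As $d\to\infty$, the sum
\[
u+\tilde u_\alpha(x_1,x_2,x_3-d,t)
\]
solves \eqref{euler} on $[0,T]$ up to an error that tends to zero in every $H^s$. By the standard energy estimate, the solution with the same initial value exists on $[0,T]$ and differs from this sum by $o(1)$ in $C^1$. So that initial value lies in $\mathcal O_n$ for large $d$. It tends to $u^0$ as $\alpha\to0$, uniformly in $d$.

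Thus every datum with a global solution that violates \eqref{gen} lies in $\bigcup_n\partial\mathcal O_n$, which is meager. All data in $\mathcal F_0$ have global solutions, so both assertions follow.
\end{proof}

\section{\sc References}
\begingroup
\renewcommand{\section}[2]{}
\endgroup

\end{document}
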